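\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sph}{\mathbb S^{N-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Semi-waves and logarithmic shift in periodic environment]{Semi-waves and logarithmic shift for monostable free boundary problems in multi-dimensional periodic environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
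We study the spreading solutions of
\[
u_t-\Delta u=f(x,u)\quad\text{for } t>0,\ x\in\Omega(t)\subset\R^N,\ N\ge2,
\]
where $f$ is monostable in $u$ and periodic in $x$, and $\partial\Omega(t)$ moves by the Stefan condition. No symmetry, smallness of the heterogeneity or regularity of the free boundary is assumed. We prove that every direction carries a unique pulsating semi-wave, whose speed is a $C^{1,1}$ function of the direction. The free boundary of a spreading solution lags behind the associated Wulff shape by at least a multiple of $\log t$, and in almost every direction we determine the exact coefficient of this shift. When $f$ is concave in $u$, a convexity property of the problem shows that the Wulff shape has neither corners nor flat parts. In that case the shift is of order $\log t$ in all directions, and the solution converges to the semi-waves uniformly in $\R^N$.
\end{abstract}
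\maketitle

\section{Introduction and main results}

This paper is concerned with the position and the profile of the spreading front in the free boundary problem
\begin{equation}\label{fbp}
\begin{cases}
u_t-\Delta u=f(x,u), & t>0,\ x\in\Omega(t),\\
u=0,\quad u_t=\mu|\nabla u|^2, & t>0,\ x\in\partial\Omega(t),\\
u(0,x)=u_0(x), & x\in\Omega(0).
\end{cases}
\end{equation}
Here $\mu>0$, $\Omega(0)$ is a bounded Lipschitz domain in $\R^N$ with $N\ge2$, and $u_0\in C(\overline{\Omega(0)})\cap H^1(\Omega(0))$ is positive in $\Omega(0)$ and zero on its boundary. The diffusion rate has been scaled to $1$. The function $f$ belongs to $C^2(\R^N\times[0,\infty))$ and satisfies
\begin{enumerate}
\item[$(\mathbf{f_p})$:] (Periodic) $f(x+k,u)=f(x,u)$ for $k\in\Z^N$;
\item[$(\mathbf{f_m})$:] (Monostable) $f(x,0)=f(x,1)=0$, $f>0$ for $0<u<1$, $f<0$ for $u>1$, and $f_u(x,0)>0>f_u(x,1)$.
\end{enumerate}
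For one of our theorems we also require
\begin{enumerate}
\item[$(\mathbf{f_c})$:] (Concave) $f_{uu}(x,u)\le0$ for $0\le u\le1$.
\end{enumerate}
The Fisher--KPP term $a(x)u(1-u)$, with $a$ positive, periodic and $C^2$, has all three properties.

In a heterogeneous medium nothing prevents different parts of the free boundary from colliding, so \eqref{fbp} is understood in the weak sense of \cite{DG,DDG}. That is, $u$ is extended by zero and solves
\begin{equation}\label{weak}
\partial_t\big(u+\ell\,\one_{\{u>0\}}\big)-\Delta u=f(x,u)
\end{equation}
in distributions, with $\ell=1/\mu$. The solution is called \emph{spreading} if $u\to1$ locally uniformly as $t\to\infty$. This happens, for example, when $\Omega(0)$ contains a large ball. We describe the free boundary by the \emph{arrival time}
\[
T(x):=\inf\{t:u(t,x)>0\},\qquad\text{so that }\ \Omega(t)=\{x:T(x)<t\}\ \text{ for } t>0 .
\]

For $f=f(u)$ the model goes back to Du and Lin \cite{DL}, and its spreading solutions are well understood. On the line they converge to a semi-wave with a constant shift \cite{DMZ}. Radial solutions in $\R^N$ do so with a logarithmic shift \cite{DMZ2}, and the free boundary of a general solution is eventually smooth and stays within a bounded distance of a sphere \cite{DMW}. These results rest on invariance under rotations and reflections.

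In heterogeneous media, the descriptions of comparable precision that we know of are one-dimensional. For time-periodic $f$, Du, Guo and Peng \cite{DGP} found the semi-wave in the logistic case. Du and Ma \cite{DM}, whose paper is the starting point of ours, treated general monostable $f$ and proved convergence to the semi-wave on the line. For logistic $f$ periodic in $x\in\R$, pulsating semi-waves were constructed by Du and Liang \cite{DLi}. When $f$ is periodic in $x\in\R^N$, no reduction to one space variable is possible, and we have not found even the existence of semi-waves in the literature. Our aim is to construct them and to determine how they govern the spreading solutions.

\medskip
We prove three theorems.

\begin{theorem}\label{thm1}
Assume $(\mathbf{f_p})$ and $(\mathbf{f_m})$. For every $e\in\Sph$ there is exactly one number $c=c_*(e)>0$ for which \eqref{weak} has a solution on $\R\times\R^N$ such that
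\begin{equation}\label{limits}
0\le u\le1,\qquad u=0\ \text{ when $x\cdot e-ct$ is large},\qquad u\to1\ \text{ uniformly as } x\cdot e-ct\to-\infty .
\end{equation}
This solution is unique up to a time shift. With $p=e/c_*(e)$ it satisfies
\begin{equation}\label{puls}
u(t+p\cdot k,x+k)=u(t,x)\quad\text{for } k\in\Z^N .
\end{equation}
Its arrival time is Lipschitz continuous, and $u_t>0$ wherever $u>0$. Moreover, $c_*\in C^{1,1}(\Sph)$.
\end{theorem}

A solution satisfying \eqref{limits} and \eqref{puls} with $p=e/c$ is called a \emph{semi-wave of slowness $p$}. We write $u_p$ for the one with $u_p(0,0)=1/2$, and $T_p$ for its arrival time. Put
\[
K:=\{re: e\in\Sph,\ 0\le r\le1/c_*(e)\},\qquad \rho(x):=\max_{p\in K}p\cdot x,\qquad W:=\{\rho\le1\}.
\]
Thus $W=\{x:x\cdot e\le c_*(e)\text{ for all }e\}$ is the Wulff shape of $c_*$. We call $e\in\Sph$ \emph{regular} if $p\cdot e$ attains its maximum over $K$ at a single point, and the unit normal of $\partial K$ has an invertible differential at that point. Almost every direction is regular, and $\rho$ has a second order Taylor expansion at each regular direction (see Section \ref{ss-thm2}).

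Two further quantities enter the results. The first is the value $\Lambda(p)$ of $\ell$ for which \eqref{weak} has a semi-wave of slowness $p$. It is a $C^{1,1}$ function near $\partial K$, with nonzero gradient. The second is a positive definite matrix $A(p)$, defined in \eqref{def-A} from the problem linearized at $u_p$.

\begin{theorem}\label{thm2}
Assume $(\mathbf{f_p})$ and $(\mathbf{f_m})$. There is $\gamma_0>0$ such that every spreading solution of \eqref{fbp} satisfies, for some constant $C$,
\begin{equation}\label{low-log}
T(x)\ge\rho(x)+\gamma_0\log|x|-C\quad\text{for } |x|\ge1 .
\end{equation}
For every regular direction $e$, and hence for almost every $e\in\Sph$,
\begin{equation}\label{exact}
\lim_{r\to\infty}\frac{T(re)-r\rho(e)}{\log r}=\gamma(e):=\frac{\tr\big(A(p)\nabla^2\rho(e)\big)}{|\nabla\Lambda(p)|},\qquad p=\nabla\rho(e).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm3}
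Assume $(\mathbf{f_p})$, $(\mathbf{f_m})$ and $(\mathbf{f_c})$.
\begin{enumerate}[\rm(i)]
\item The sets $K$ and $W$ are uniformly convex and have $C^{1,1}$ boundaries.
\item There is $\gamma_1>0$ such that every spreading solution satisfies, for some $C$ and all large $t$,
\[
(t-\gamma_1\log t-C)\,W\subset\Omega(t)\subset(t-\gamma_0\log t+C)\,W .
\]
\item For every spreading solution and every $R>0$, with $p=\nabla\rho(x)$,
\[
\begin{cases}
\displaystyle\lim_{t\to\infty}\ \sup_{x\ne0}\big|u(t,x)-u_p\big(t-T(x)+T_p(x),x\big)\big|=0,\\[2mm]
\displaystyle\lim_{|x|\to\infty}\ \sup_{|y|\le R}\big|T(x+y)-T(x)-T_p(x+y)+T_p(x)\big|=0 .
\end{cases}
\]
\end{enumerate}
\end{theorem}

By \eqref{exact}, the free boundary meets a regular ray at distance $\rho(e)^{-1}[t-\gamma(e)\log t]+o(\log t)$ from the origin. If $f$ does not depend on $x$, every direction is regular and this is the logarithmic term of \cite{DMZ2}. We do not prove that the remainder converges, as it does in \cite{DMZ2}. We also leave open whether every direction is regular under $(\mathbf{f_c})$, and what replaces (iii) without $(\mathbf{f_c})$.

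It is useful to compare with the periodic equation without a free boundary. There pulsating fronts and the Wulff shape are classical \cite{GF,BH,W,R}. For KPP reactions, Shabani \cite{S} found the logarithmic shift from the equation linearized at $u=0$. That linearization does not determine the speed in \eqref{fbp}, where the front is pushed from behind as in the bistable case. For bistable and ignition reactions, Guo, Hamel and Rossi \cite{GHR} showed that pulsating fronts appear along suitable sequences of times and points, and the survey \cite{R2} lists full convergence in profile as an open problem. Bistable Wulff shapes can have corners \cite{GR}, so Theorem \ref{thm3}(i) is not a general feature of pushed fronts.

The proofs use three ideas. First, the time lag between two solutions at the free boundary is bounded linearly by their lag in the interior, whatever singularities occur (Lemma \ref{lem-shift}). Second, this bound lets us linearize the problem at a semi-wave. The linearization defines a Markov kernel, and the arrival time behaves at large scales like a solution of
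\begin{equation}\label{effective}
\Lambda(\nabla T)-\tr\big(A(\nabla T)\nabla^2T\big)=1/\mu .
\end{equation}
Third, under $(\mathbf{f_c})$, averaging the times at which two semi-waves reach each level gives a supersolution of the time-integrated problem. This makes $\Lambda$ convex.

Several tools are borrowed. The time integral of $u$ is Duvaut's transform \cite{Dv}. Lemma \ref{lem-caf} and the Lipschitz bound for $T$ follow Caffarelli \cite{C}. The barriers in Lemma \ref{lem-FM} are of Fife--McLeod type \cite{FM}, and the sliding argument in Lemma \ref{lem-mono} follows \cite{BH2}. Lemma \ref{lem-eff} is a form of the perturbed test function method \cite{E}, and the infimal convolution in Section \ref{ss-convex} is in the spirit of \cite{ALL}.

Section 2 deals with the existence and uniqueness of semi-waves. In Section 3 we study their dependence on $p$, finish the proof of Theorem \ref{thm1} and prove Theorem \ref{thm3}(i). Section 4 contains the estimates for spreading solutions.

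For other heterogeneous free boundary models on the line we refer to \cite{DDL,LZ,DMaW}. A logarithmic error in the periodic homogenization of viscous quadratic Hamilton--Jacobi equations is established in \cite{LTY}.

\section{Existence and uniqueness of semi-waves}

It is important to let $\ell$ vary. We put $\ell_0=1/\mu$ and allow any $\ell\in I:=[\ell_0/2,2\ell_0]$ in \eqref{weak}. Objects attached to a solution $\tilde u$ or $u_n$ carry the same tilde or index. Fix $L$, $\sigma>0$ and $\theta_0\in(1/2,1)$ with
\begin{equation}\label{consts}
|f_u|\le L\ \text{ for } 0\le u\le2,\qquad f_u\le-2\sigma\ \text{ for } |u-1|\le1-\theta_0 .
\end{equation}
Let $\omega(x)=A_0+|x|^2$, where $A_0\ge1$ is so large that $\Delta\omega\le\sigma\omega$ and $\Delta(\omega^4)\le\sigma\omega^4$. The letters $c,C,C'$ denote positive constants that may change from line to line.

\subsection{Weak solutions}
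We use two known facts about bounded solutions in $H^1_{loc}$.
\begin{enumerate}
\item[(W1)] The initial value problem in $\R^N$ has a unique solution for bounded continuous $u_0\ge0$ in $H^1_{loc}$. A subsolution and a supersolution stay ordered if their enthalpies $u+\ell\one_{\{u>0\}}$ are ordered initially. See \cite{DG} and \cite[Section 2]{DDG}; the approximation and duality arguments there do not use the regularity of $\partial\Omega(0)$.
\item[(W2)] Solutions are continuous. Their interior modulus of continuity \cite{DB} and their interior $H^1$ norm in $(t,x)$ are controlled by $\sup u$, $f$, $N$ and $I$. The second bound is the local energy estimate, obtained by testing the approximate equations with $u$ and $u_t$.
\end{enumerate}
Comparison with $\eps e^{-Ct}\varphi$, where $\varphi$ is the principal Dirichlet eigenfunction of a small ball, shows that positivity persists in time. Hence
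\[
\Omega:=\{u>0\}=\{(t,x):t>T(x)\},
\]
and $u$ is a classical solution in $\Omega$. We extend solutions of initial value problems by zero for $t<0$. All solutions below then vanish for very negative $t$, locally uniformly in $x$, and we set
\[
w(t,x):=\int_{-\infty}^tu(s,x)\,ds,\qquad F(t,x):=\int_{-\infty}^tf(x,u(s,x))\,ds\le Lw(t,x).
\]
Away from the support of the initial function,
\begin{equation}\label{eq-w}
w_t-\Delta w=F-\ell\,\one_\Omega .
\end{equation}
Thus $w\in W^{1,2}_{q,loc}$ for all $q<\infty$, and $\nabla w$ is continuous and vanishes outside $\Omega$.

In \cite{DG,DDG} the function $\one_\Omega$ is replaced by some $\alpha\in[0,1]$ that equals $1$ in $\Omega$. Since $w_t-\Delta w$ and $F$ vanish a.e.\ on $\{w=0\}$, the integrated equation forces $\alpha=\one_\Omega$. For the same reason, the locally uniform limits taken below again solve \eqref{weak}.

\begin{lemma}\label{lem-caf}
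There are $c_0,C_1>0$ with the following properties. Suppose that $(t_0,x_0)\in\overline\Omega$ and that \eqref{eq-w} holds near the closure of $Q=(t_0-1,t_0]\times B_1(x_0)$.
\begin{enumerate}[\rm(a)]
\item $\max_{\overline{B_r(x_0)}}w(t_0,\cdot)\ge c_0r^2$ for $0<r\le1$.
\item Let $v\in C(\overline{Q\cap\Omega})$ satisfy $v\ge-\eps$ and $v_t-\Delta v+Lv\ge-\eps$ in $Q\cap\Omega$. If $v\ge0$ on $\partial\Omega$ and $v\ge C_1\eps$ on $\{w\ge c_0\}$, then $v(t_0,x_0)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $(t_0,x_0)\in\Omega$. For small $c_0$, the function $b=2c_0(|x-x_0|^2+t_0-t)-w$ satisfies $b_t-\Delta b\ge\ell/2$ in $\{0<w<c_0\}$. Note that $b(t_0,x_0)<0$.

If (a) fails, then $b\ge0$ on the parabolic boundary of $\Omega\cap((t_0-r^2,t_0]\times B_r(x_0))$, which contradicts the maximum principle. For (b), take $C=\max\{4/\ell_0,1/c_0\}$ and $C_1=e^LCc_0$. The function $e^{L(t-t_0)}v+C\eps b$ is supercaloric in $Q\cap\{0<w<c_0\}$ and nonnegative on the parabolic boundary of this set. Hence $v(t_0,x_0)\ge0$.
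\end{proof}

Since $u_t-\Delta u\le Lu$ in $\R^N$, part (a) shows that $\Omega(t)$ lies within a finite distance of $\Omega(0)$ for each $t$.

\subsection{Fronts}
For $0\le\theta<1$ let
\[
T(x,\theta):=\inf\{t:u(s,x)>\theta\text{ for all }s>t\},\qquad\text{so that } T(x,0)=T(x).
\]
A solution $0\le u\le1$ on $\R\times O$, with $O\subset\R^N$ open, is a \emph{front in $O$} if $T$ is finite and
\begin{equation}\label{front}
T(y,\theta)\le T(x)+C(\theta)+C(0)|x-y|\quad\text{for } x,y\in O,\ 0\le\theta<1 .
\end{equation}
A front is \emph{entire} if $O=\R^N$, and \emph{monotone} if it is nondecreasing in $t$. Estimates for fronts may depend on the constants in \eqref{front}, and are asserted at distance at least $10$ from $\partial O$. Sequences and families of fronts are assumed to share these constants.

\begin{lemma}\label{lem-front}
Monotone fronts have the following properties.
\begin{enumerate}[\rm(a)]
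\item Let $Q$ be as in Lemma \ref{lem-caf}. If $z\in C(\overline{Q\cap\Omega})$ satisfies $z\le1$ and $z_t-\Delta z\le1$ in $Q\cap\Omega$, and $z\le0$ on $\partial\Omega$, then $z\le Cu$ at $(t_0,x_0)$.
\item $T(\cdot)$ is Lipschitz continuous, and $u(T(x)+s,x)\ge cs$ for $0\le s\le1$.
\item For each $\eta>0$, we have $u_t+|\nabla u|\le C_\eta$ on $\{u\ge\eta\}$ and $u_t\ge c_\eta$ on $\{\eta\le u\le1-\eta\}$. Also $u<1$.
\item Monotone fronts in $B_{R_n}$, with $R_n\to\infty$ and $T_n(0)$ bounded, converge along a subsequence to an entire front, and $T_n\to T$ locally uniformly in $\R^N\times[0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{front}, $w\le Cu$ where $u\le1/2$. So $u\ge c$ on $\{w\ge c_0\}$, and Lemma \ref{lem-caf}(b) applies to $Cu-z$.

(b) We work in $\{t\le T(x)+M\}$ with $M$ large and fixed, where $w$ and $\nabla w$ are bounded. There
\[
F(t,x+y)-F(t,x)=O(|y|)+\int_{-\infty}^ta(s)\,\partial_s[w(s,x+y)-w(s,x)]\,ds ,
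\]
where $a(s)$ is the mean of $f_u(x,\cdot)$ between $u(s,x)$ and $u(s,x+y)$. By monotonicity $a$ has bounded variation. An integration by parts now shows that $F$ is Lipschitz in $x$. So (a) applies to a multiple of each directional derivative of $w$, and gives $|\nabla w|\le Cw_t$.

Hence $w$ is nondecreasing along the lines $s\mapsto(t+Cs,x+s\nu)$, $|\nu|\le1$, and $T$ is Lipschitz. By Lemma \ref{lem-caf}(a),
\[
s\,u(T(x)+s,x)\ge w(T(x)+s,x)\ge\sup_{B_{s/C}(x)}w(T(x),\cdot)\ge cs^2 .
\]

(c) The upper bounds follow from (W2) and interior estimates. If $u_t(t_0,x_0)=0$ at a point of $\Omega$, the strong maximum principle gives $u_t(\cdot,x_0)=0$ on $(T(x_0),t_0)$, which is impossible. So $u_t>0$ in $\Omega$ and $u<1$. The same argument applies to limits of fronts, which gives the uniform lower bound.

(d) By (W2) and (c), we get convergence of $u_n$, and of $T_n$ for $\theta>0$. By (b), $0\le T_n(x,\theta)-T_n(x)\le C\theta$ for small $\theta$.
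\end{proof}

Let $\varphi$ be the principal Dirichlet eigenfunction of $-\Delta$ in a ball centred at $0$, extended by zero. We take the ball so large that the eigenvalue is less than $\min f_u(\cdot,0)$. Small multiples of translates of $\varphi$ are stationary subsolutions. Fix one such multiple $\underline u=\eps\varphi\le1/2$.

\begin{lemma}\label{lem-width}
Let $\emptyset\ne\mathcal Z\subset\Z^N$, and let $u$ be the solution with $u_0=\max_{k\in\mathcal Z}\underline u(\cdot-k)$. Then $u$ is nondecreasing in $t$ and satisfies \eqref{front} in $\R^N$, with constants depending only on $f$, $N$ and $I$.
\end{lemma}

\begin{proof}
Monotonicity follows from (W1). We claim that for $\eta>0$ and $\theta<1$ there is $s$ such that $u(t,x)\ge\eta$ implies $u(t+s,\cdot)>\theta$ in $B_2(x)$. Otherwise we take a limit of translates and then let $t\to\infty$. This gives a solution $0\le U\le1$ of $-\Delta U=f(x,U)$ in $\R^N$ with $U\not\equiv0$ and $U\not\equiv1$. Then $U>0$, and sliding a small multiple of $\varphi$ under $U$ gives $\inf U>0$. By $(\mathbf{f_m})$, $U\equiv1$, a contradiction. Iterating the claim, we obtain
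\begin{equation}\label{chain}
T(y,\theta)\le T(x,\eta)+C(\eta,\theta)+C|x-y| .
\end{equation}

It remains to bound $m:=\sup\{T(x,1/2)-T(x):T(x)\le t\}$ independently of $t$. This number is finite by \eqref{chain}, because $\Omega(t+1)$ lies within a finite distance of $\mathcal Z$. Choose $x$ attaining the supremum to within $1$. If $x$ is within distance $2$ of the support of $u_0$, then \eqref{chain} bounds $m$.

Otherwise Lemma \ref{lem-caf}(a) gives $y$ with $|y-x|\le1$ and $w(T(x),y)\ge c_0$. Then $T(y)\le t$, and so
\[
T(x)-T(y)\le[T(x,1/2)-m+1]-[T(y,1/2)-m]\le C .
\]
Therefore $u(T(x),y)\ge c_0/C$, and \eqref{chain} gives $T(x,1/2)\le T(x)+C'$. Thus $m\le C'+1$.
\end{proof}

\subsection{Comparison of fronts}
The next lemma takes the place of Hopf's lemma. It turns a gap in the interior into a time shift of the same order, up to the free boundary.

\begin{lemma}\label{lem-shift}
For each $M\ge1$ there are $\eta\in(0,1/2)$ and $\eps_0,C_2>0$ with the following property. Let $u,\tilde u$ be solutions on $\R\times B_5(x_0)$ with values in $[0,1]$, and let $0<\eps\le\eps_0$ and $\tilde\ell\le\ell+\eps$. Suppose that in $(-\infty,t_0]\times B_3(x_0)$,
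\[
u=0\ \text{ for } t\le t_0-M,\qquad \tilde u\ge u,\qquad \tilde u-u\ge C_2\eps\ \text{ wherever }\max_{s\le t}u(s,x)\ge\eta .
\]
Then $\tilde u(t-\eps,x_0)\ge u(t,x_0)$ for $t\le t_0$.
\end{lemma}

\begin{proof}
We work in $t\le t_0$ and take $\eta\le c_0/(2M)$. Put $z=\tilde w(t-\eps,x)-w(t,x)$, so that $z\ge\tilde w-w-\eps\ge-\eps$. We have $z\ge0$ outside $\Omega$. In $\Omega$, \eqref{eq-w} gives
\[
z_t-\Delta z\ge-L(\tilde w-w)-L\eps-\eps\ge-Lz-(2L+1)\eps .
\]
If $w(t,x)\ge c_0$, then $u(s,x)\ge\eta$ on a set of times $s\le t$ of measure at least $c_0/2$. Hence $z\ge(C_2c_0/2-1)\eps$ on $\{w\ge c_0\}$. For large $C_2$, Lemma \ref{lem-caf}(b) yields $z\ge0$ for $x\in B_2(x_0)$. In particular, $\tilde u(t-\eps,x)>0$ in this part of $\Omega$.

Now put $v=\tilde u(t-\eps,x)-u(t,x)$ for $x\in B_2(x_0)$. It satisfies $|v_t-\Delta v|\le L|v|$ in $\Omega$, and $v\ge0$ outside $\Omega$. So its negative part $v^-$ is a subsolution of $\partial_t-\Delta-L$ in the whole cylinder. Also $v^-\le|\tilde u(t-\eps,x)-\tilde u(t,x)|$, which is $O(\eps)$ in $L^2_{loc}$ by (W2). The local maximum estimate gives $v^-\le C\eps$ for $x\in B_1(x_0)$.

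By (W2) and persistence of positivity, $\tilde u$ is a classical solution in a neighbourhood of fixed size of each point of $\{w\ge c_0\}$. So $\tilde u_t$ is bounded near this set, and $v\ge(C_2-C)\eps$ on it. A second application of Lemma \ref{lem-caf}(b) gives $v(t,x_0)\ge0$.
\end{proof}

\begin{corollary}\label{cor-shift}
There are $\eta,\eps_0>0$, $\theta_1\in(\theta_0,1)$ and $C_3\ge1$ with the following property. Let $u,\tilde u$ be monotone fronts with $\tilde\ell\le\ell+\eps$, where $0<\eps\le\eps_0$. If
\[
T-\tilde T\ge0\ \text{ on } B_3(x_0)\times[0,\theta_1],\qquad T-\tilde T\ge C_3\eps\ \text{ on } B_3(x_0)\times[\eta,\theta_1],
\]
then $T-\tilde T\ge\eps$ on $\{x_0\}\times[0,\theta_1]$.
\end{corollary}

\begin{proof}
Let $t_0=T(x_0,1/2)$. By compactness and the strong maximum principle, $u\le\theta_1<1$ in $(-\infty,t_0+1]\times B_3(x_0)$. If $C_3\eps\le1$, then at points with $t\le t_0$ and $u\ge\eta$ we have
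\[
\tilde u(t,x)\ge u(t+C_3\eps,x)\ge u(t,x)+cC_3\eps .
\]
Lemma \ref{lem-shift} gives the conclusion for $\theta\le1/2$. For larger $\theta$ it is part of the hypothesis.
\end{proof}

The levels above $\theta_0$ are controlled by those below.

\begin{lemma}\label{lem-tail}
{\rm(a)} If two entire fronts satisfy $u\le\tilde u$ on $\{\tilde u\le\theta_0\}$, then $u\le\tilde u$ everywhere.

{\rm(b)} Let $\delta$ be small and $R=\delta^{-1/2}$. Let $u,\tilde u$ be monotone fronts in $B_{2R}$ with $T-\tilde T\ge-C\delta\omega$ on $B_R\times[0,\theta_0]$. Then $\tilde u-u\ge-C'\delta\omega$ on $\{\tilde u\ge\theta_0,\ |x|\le R\}$. Moreover, on each compact subset of $\R^N\times[0,1)$, the quotient $(T-\tilde T)/\delta$ is bounded below as $\delta\to0$.
\end{lemma}

\begin{proof}
By \eqref{consts}, $(u-\tilde u)^+$ is a bounded subsolution of $\partial_t-\Delta+2\sigma$ in $\{\tilde u>\theta_0\}$. This gives (a). In (b), Lemma \ref{lem-front}(c) gives $u-\tilde u\le C'\delta\omega$ on $\{\tilde u=\theta_0\}$. Also $\delta\omega\ge1$ for $|x|=R$, and $\omega$ is a supersolution. This proves the first assertion, and the second follows from Lemma \ref{lem-front}(c).
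\end{proof}

\begin{lemma}\label{lem-FM}
Let $\theta'=(1+\theta_0)/2$, and let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1/4]$ and $\zeta=1$ on $[\theta',1]$. Let $0\le u\le1$ be a solution on $[t_1,\infty)\times\R^N$ that is nondecreasing in $t$, with $u_t\ge c$ and $|\nabla u|\le C$ on $\{1/4\le u\le\theta'\}$. For large $C_4$ and small $|\eps|$, the function
\[
u^\eps:=U+\eps e^{-\sigma t}\zeta(U),\qquad U(t,x):=u\big(t_1+t+C_4\eps(1-e^{-\sigma t}),x\big),\qquad t\ge0,
\]
is a supersolution if $\eps>0$ and a subsolution if $\eps<0$.
\end{lemma}

\begin{proof}
Put $b=\eps e^{-\sigma t}$. In $\{U<1/4\}$ the error in \eqref{weak} is $C_4\sigma b$ times the nonnegative measure $\partial_t(u+\ell\one_\Omega)$. In $\{U>0\}$ it equals
\[
(1+b\zeta')\big(C_4\sigma b\,u_t+f(x,U)\big)-\sigma b\zeta-b\zeta''|\nabla U|^2-f(x,U+b\zeta).
\]
This has the sign of $b$: for $U\ge\theta'$ by \eqref{consts}, and for $1/4\le U\le\theta'$ by the choice of $C_4$.
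\end{proof}

\begin{lemma}\label{lem-mono}
Every entire front is monotone.
\end{lemma}

\begin{proof}
By \eqref{front} and Lemma \ref{lem-tail}(a), $u(\cdot+s,\cdot)\ge u$ for large $s$. Let $s_*\ge0$ be the smallest number such that this holds for all $s\ge s_*$, and suppose $s_*>0$.

For fixed $M$ and $\eta$, the difference $u(t+s_*,x)-u(t,x)$ has a positive lower bound on the set where $t\le T(x)+M$ and $\max_{s\le t}u(s,x)\ge\eta$. Otherwise a limit $\hat u$ of translates of $u$ would touch $\hat u(\cdot+s_*,\cdot)$ from below at a point $(t_0,x_0)\in\hat\Omega$. The strong maximum principle would then give $\hat u(\hat T(x_0)+s_*,x_0)=0$, which is impossible.

Apply Lemma \ref{lem-shift} at each $x$, with $t_0=T(x,\theta_0)$. For all small $\eps$ we get $u(t+s_*-\eps,x)\ge u(t,x)$ for $t\le T(x,\theta_0)$. By Lemma \ref{lem-tail}(a) this holds everywhere, contrary to the choice of $s_*$.
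\end{proof}

In particular, semi-waves are monotone fronts.

\begin{lemma}\label{lem-speed}
Let $u$ be an entire front, and suppose that a semi-wave $u_p$ exists for the same $\ell$. Let $s\ge0$. If $T(x)\ge s\,p\cdot x-C$ in $\R^N$, then $s\ge1$. If $T(x)\le s\,p\cdot x+C$ in $\R^N$, then $s\le1$.
\end{lemma}

\begin{proof}
In the first case $s>0$, since otherwise $u\equiv0$ by (W1). Apply Lemma \ref{lem-FM} to $u_p$ with a fixed $\eps>0$ and $t_1=-n/s+C'$. For large $C'$ independent of $n$, we have $u(-n,\cdot)\le u_p^\eps(0,\cdot)$. Comparison gives $T(0)+n\ge n/s-O(1)$ as $n\to\infty$, and so $s\ge1$.

In the second case we may assume $s>0$. Taking $\eps<0$ and $t_1=-n/s-C'$ gives $T(0)+n\le n/s+O(1)$.
\end{proof}

The following notion is used repeatedly. Let $\delta_n\to0^+$ and $R_n=\delta_n^{-1/2}$. Let $u_n,\tilde u_n$ be monotone fronts in $B_{2R_n}$ converging to entire fronts $u,\tilde u$, and put
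\[
\kappa_n:=\frac{\ell_n-\tilde\ell_n}{\delta_n},\qquad D_n:=\frac{T_n-\tilde T_n}{\delta_n},\qquad v_n:=\frac{\tilde u_n-u_n}{\delta_n}.
\]
We call $(u_n,\tilde u_n)$ a \emph{touching sequence} if
\begin{equation}\label{touch}
\kappa_n\ge-C,\qquad D_n\ge-C\omega\ \text{ on } B_{R_n}\times[0,\theta_0],\qquad D_n(x_n,\theta_n)=0
\end{equation}
for some bounded sequence $x_n$ and some $\theta_n\in[0,\theta_0]$.

\begin{lemma}\label{lem-touch}
For a touching sequence there are, along a subsequence, points $(t_n,y_n)\to(t_0,x_0)\in\Omega$ with $v_n(t_n,y_n)\le C$. The component $U$ of $\Omega(t_0)$ containing $x_0$ is also a component of $\tilde\Omega(t_0)$, and $u=\tilde u$ on $(-\infty,t_0]\times U$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-tail}(b), $u\le\tilde u$ and $D_n\ge-C$ on $B_3(x_n)\times[0,\theta_1]$. We enlarge $C$ so that $\kappa_n\ge-C$. Apply Corollary \ref{cor-shift} to $T_n$ and $\tilde T_n-C\delta_n$, with $\eps=2C\delta_n$. Its conclusion fails at $(x_n,\theta_n)$. Hence $D_n\le2CC_3$ at some $(y_n,\theta_n')\in B_3(x_n)\times[\eta,\theta_1]$. With $t_n=T_n(y_n,\theta_n')$ this gives the first assertion, and $u(t_0,x_0)=\tilde u(t_0,x_0)>0$.

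Any path in $U$ lies in $\Omega(t)$ for $t$ close to $t_0$. So the strong maximum principle gives $u(t,x)=\tilde u(t,x)$ for $x\in U$ and $T(x)<t\le t_0$. By continuity $\tilde u(T(x),x)=0$ for $x\in U$, and $\tilde u(t_0,\cdot)=0$ on $\partial U$.
\end{proof}

\subsection{Construction of the semi-waves}
We call an entire front \emph{connected} if there is $C$ such that any $x,y\in\R^N$ can be joined by a path on which $T\le\max\{T(x),T(y)\}+C$. Semi-waves are connected.

For a connected front each set $\Omega(t)$ is connected. Indeed, $T$ is unbounded below on every component $U$ of $\Omega(t)$, since otherwise the maximum principle would give $u=0$ on $(-\infty,t]\times U$. Applying Lemma \ref{lem-touch} to constant sequences, and then \eqref{eq-w} and (W1), we obtain for connected fronts
\begin{equation}\label{strong}
\tilde\ell\le\ell,\quad\min_{\R^N\times[0,\theta_0]}(T-\tilde T)=0\qquad\Longrightarrow\qquad\tilde\ell=\ell,\quad\tilde u\equiv u .
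\end{equation}

\begin{lemma}\label{lem-extract}
Let $\mathcal F$ be a nonempty family of connected entire fronts with the same $\ell$. Suppose that $\mathcal F$ is invariant under time shifts and translations by $\Z^N$, and closed under the limits in Lemma \ref{lem-front}{\rm(d)}. Then for each $k\in\Z^N$ it contains a semi-wave whose slowness $p$ satisfies
\[
p\cdot k=s:=\sup\{T(x+k,\theta)-T(x,\theta):u\in\mathcal F,\ x\in\R^N,\ 0\le\theta\le\theta_0\}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem-front}(d) the supremum is attained. By \eqref{strong}, a maximizer satisfies $u(t+s,x+k)\equiv u(t,x)$. The members of $\mathcal F$ with this property form a family of the same kind. We repeat the argument in this smaller family, with $k$ replaced successively by each basis vector of $\Z^N$. The result is a front satisfying \eqref{puls} for some $p$ with $p\cdot k=s$. Finally $p\ne0$, since $T$ is unbounded below.
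\end{proof}

\begin{proposition}\label{prop-liouville}
Let $p\ne0$, and let $u$ be an entire front with $T(x+z)-T(x)=p\cdot z+o(|z|)$ as $|z|\to\infty$, uniformly in $x$. Then $u$ is a semi-wave of slowness $p$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ consist of all fronts that are limits of time shifts and lattice translates of $u$. Its members satisfy the same hypothesis. They are connected: use the broken line through $x$, $x-rp$, $y-rp$ and $y$, with $r$ large. Every semi-wave in $\mathcal F$ has slowness $p$. So Lemma \ref{lem-extract}, applied to $\pm k$, gives $T(x+k,\theta)=T(x,\theta)+p\cdot k$ for $\theta\le\theta_0$. Lemma \ref{lem-tail}(a) now yields \eqref{puls}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}, except for the regularity of $c_*$]
\

\textbf{Step 1:} \underline{Existence}. Let $u$ be as in Lemma \ref{lem-width} with $\mathcal Z=\{k:k\cdot e\le0\}$. By comparison,
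\begin{equation}\label{order}
T(x+j)\ge T(x)\quad\text{for } j\in\Z^N\text{ with } j\cdot e\ge0 .
\end{equation}
Let $\mathcal F$ consist of all limits of $u(t+t_n,x+k_n)$, where $k_n\in\Z^N$, $k_n\cdot e\to\infty$ and $t_n-T(k_n)$ is bounded. Its members are entire fronts satisfying \eqref{order}. Together with \eqref{front} this gives $T(y)\le T(x)+C$ whenever $y\cdot e\le x\cdot e$, so they are connected. Lemma \ref{lem-extract} provides a semi-wave, and by \eqref{order} its slowness is a positive multiple of $e$.

\textbf{Step 2:} \underline{Uniqueness}. A solution satisfying \eqref{limits} is an entire front, and hence a semi-wave by Proposition \ref{prop-liouville}. Its speed is unique by Lemma \ref{lem-speed}. For two semi-waves of the same slowness, $T-\tilde T$ is periodic in $x$. By \eqref{strong}, they have the same $\ell$ and differ by a time shift. The remaining properties are contained in Lemma \ref{lem-front}.
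\end{proof}

\section{Dependence of the semi-wave on its slowness}

Section 2 gives a slowness $p(e,\ell)$ for each $(e,\ell)\in\Sph\times I$, and the corresponding semi-waves satisfy \eqref{front} with common constants. By compactness and uniqueness, $p$ and $u_p$ depend continuously on $(e,\ell)$. By Step 2 above, the map $(e,\ell)\mapsto p$ is injective. By invariance of domain, the image $\mathcal O$ of $\Sph\times\operatorname{int}I$ is an open neighbourhood of $\partial K$, and $\ell=\Lambda(p)$ is continuous on it. We write
\[
T_p(x,\theta)=p\cdot x+\chi_p(x,\theta),\qquad\chi_p\text{ periodic in }x,\qquad\chi_p(0,1/2)=0 .
\]
All constants in this section are uniform in $p\in\mathcal O$.

\subsection{The linearized problem}
Fix $p$ and write $u=u_p$, $\ell=\Lambda(p)$, $a=f_u(x,u)$ and $\lambda=L+1$. On $\Omega$ we use both $(t,x)$ and $(x,\theta)$ as coordinates, where $\theta=u(t,x)$. The operators $\nabla$ and $\Delta$ always act at fixed $t$. A function is \emph{periodic} if it is invariant under $(t,x)\mapsto(t+p\cdot k,x+k)$ for $k\in\Z^N$. For periodic functions, $\|\cdot\|_2$ denotes the norm in $L^2(\R\times\Box)$, where $\Box=[0,1]^N$.

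For small $\beta>0$, both $e^{-\beta(t-p\cdot x)}$ and $\omega e^{-\beta(t-p\cdot x)}$ are supersolutions of $\partial_t-\Delta+2\sigma$. The maximum principle and interior estimates give
\begin{equation}\label{decay}
1-u+u_t+|\nabla u|\le Ce^{-\beta(t-p\cdot x)}\quad\text{for }\theta\ge\theta_0 .
\end{equation}
Together with (W2), this shows $\|u_t\|_2+\|\nabla u\|_2\le C$. The weight
\[
\Upsilon:=1+u_t^{-1/4}\,\one_{\{\theta>\theta_0\}}\qquad\text{satisfies}\qquad\sup_x\int_0^1\Upsilon^2\,d\theta\le C .
\]

In $\{\theta>\theta_0\}$ the functions $u_t$ and $\omega^4(x-k)$ are positive supersolutions of $\partial_t-\Delta-a$. Hence so is their geometric mean $u_t^{3/4}\omega(x-k)$. Suppose that $v=u_tD$ solves $v_t-\Delta v=av$ in $\Omega\cap\{t<t_*\}$, and is bounded below by a multiple of $-\omega$ where $\theta\ge\theta_0$. Then the maximum principle gives, for $t<t_*$,
\begin{equation}\label{tailbar}
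D\ge-\omega(x-k)\ \text{ for }\theta\le\theta_0\quad\Longrightarrow\quad D\ge-C\omega(x-k)\Upsilon\ \text{ for all }\theta,
\end{equation}
with $C$ independent of $D$ and $k$.

For a Borel function $H$ on $\Omega$ bounded by a polynomial in $x$, let $GH$ be the solution of
\[
Y_t-\Delta Y+\lambda Y=H\ \text{ in }\Omega,\qquad Y=0\ \text{ on }\partial\Omega,
\]
with polynomial growth. It is obtained by exhausting $\Omega$ with unions of cylinders. The boundary values are attained continuously, because near $\partial\Omega$ the barrier $Cu-w$ is at least $u$ and satisfies $(\partial_t-\Delta)(Cu-w)\ge\ell/2$. Let $\Gamma$ be the fundamental solution of $\partial_t-\Delta+\lambda$. Then
\begin{equation}\label{green}
|GH|\le\Gamma*|H|,\qquad|GH|\le C\|H\|_\infty\,u,\qquad\|G\dv E\|_2\le C\|E\|_2 .
\end{equation}
The first bound extends $G$ to periodic functions in $L^2$. The last is the energy inequality, for periodic $E$ with $E,\dv E\in L^2$. The value of $GH$ at time $t$ depends only on $H$ at earlier times. If $H$ is nonnegative and nondecreasing in $t$, then so is $GH$, by comparison with its time shifts.

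Define
\[
\cA Z:=G\Big[(a+\lambda)Z-\int_0^\theta f_{uu}(x,\vartheta)Z(x,\vartheta)\,d\vartheta\Big].
\]
If $Z(x,0)=0$ and $Z$ is monotone in $\theta$, the bracket equals $\int_0^\theta(a+\lambda)\,dZ$. Hence $\cA u=u$, and $\cA$ preserves the cone $\mathcal C$ of functions that vanish at $\theta=0$ and are nondecreasing in $\theta$. Let $\mathcal X=C(\TT^N\times[0,1])$, where $\TT^N=\R^N/\Z^N$.

\begin{lemma}\label{lem-m}
The operators $G$ and $\cA$ map $\mathcal X$ into itself. There is a signed measure $m$ on $\TT^N\times[0,1]$ such that
\[
\|m\|\le C,\qquad m\circ\cA=m\ \text{ on }\mathcal X,\qquad m(u)=1,\qquad m\ge0\ \text{ on }\mathcal C\cap\mathcal X .
\]
Under $(\mathbf{f_c})$, $m$ is a positive measure. If $Y\in\mathcal X$ and $|Y|\le Y_1(t,x)+Y_2(x)$ with $Y_1,Y_2\ge0$ periodic, then
\begin{equation}\label{weaknorm}
|m(Y)|\le C\big(\|Y_1\|_2+\|Y_2\|_{L^1(\TT^N)}\big).
\end{equation}
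\end{lemma}

\begin{proof}
Let $H$ be periodic with $|H|\le1$, and independent of $\theta$ for $\theta\ge\theta_2$. In $\{\theta>\theta_2\}$ the difference $GH(t+h,x)-GH(t,x)$ solves the homogeneous equation. So it is $O(e^{-\beta(t-p\cdot x)})$, uniformly in $h>0$. With \eqref{green} and interior estimates, this shows that $GH\in\mathcal X$, with a modulus of continuity in $\theta$ depending only on $\theta_2$. By uniform approximation, $G$ and $\cA$ preserve $\mathcal X$.

Fix $\theta_2\ge\theta_0$ with $(1-\theta_2)\sup_{0\le u\le1}|f_{uu}|\le\sigma/2$, and let $\|Z\|_\infty\le1$. For $\theta\ge\theta_2$, replace the bracket in $\cA Z$ by $-\int_0^{\theta_2}f_{uu}Z\,d\vartheta$. By \eqref{consts} this changes $\cA Z$ by at most $1-3\sigma/(2\lambda)$. Interpolating the resulting function piecewise linearly in $\theta$, we obtain
\[
\cA Z=Z_1+Z_2,\qquad\|Z_1\|_\infty\le1-\sigma/\lambda,\qquad Cu\pm Z_2\in\mathcal C\cap\mathcal X .
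\]
The functionals $m_j(Z)=\int_{\TT^N}\cA^jZ(x,1)\,dx$ are nonnegative on $\mathcal C\cap\mathcal X$ and satisfy $m_j(u)=1$. Hence $\|m_{j+1}\|\le(1-\sigma/\lambda)\|m_j\|+C$, and they are bounded. Let $m$ be a weak limit point of their Ces\`aro means. Under $(\mathbf{f_c})$ the operator $\cA$ preserves nonnegativity, so $m$ is positive.

For \eqref{weaknorm}, put $\mathcal B=\int\Gamma\,dt$. Then $|\cA Y|\le C\Gamma*Y_1+C\mathcal B*(Y_2+\int Y_1u_t\,dt)$, and by iteration
\[
|\cA^{2N}Y|\le C\,\Gamma^{*2N}*Y_1+C\,\mathcal B^{*2N}*Y_2+C\sum_{i=0}^{2N-1}\mathcal B^{*(2N-i)}*\int(\Gamma^{*i}*Y_1)u_t\,dt .
\]
The kernels $\Gamma^{*j}$ and $\mathcal B^{*j}$ are bounded and decay exponentially when $j\ge N$. So for $i\ge N$ the last integral is at most $C\|Y_1\|_2$. For $i<N$ its norm in $L^1(\TT^N)$ is at most $C\|Y_1\|_2\|u_t\|_2$. Since $m(Y)=m(\cA^{2N}Y)$, the estimate follows.
\end{proof}

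For bounded Borel functions $\phi$ on $\Omega$ (periodic in the second formula), define
\[
\sP\phi:=\partial_\theta\,\cA\Big(\int_0^\theta\phi\,d\vartheta\Big),\qquad\pi(\phi):=m\Big(\int_0^\theta\phi\,d\vartheta\Big),\qquad g:=\partial_\theta\,G1\ge0 .
\]
The function $y=u_t\,\sP\phi$ solves $y_t-\Delta y+\lambda y=(a+\lambda)u_t\phi$ in $\Omega$. By interior estimates, $\sP\phi$ is continuous and depends continuously on $\phi$ under bounded pointwise convergence. Since $\cA$ preserves $\mathcal C$ and fixes $u$, the operator $\sP$ is given by a Markov kernel on $\Omega$. This kernel moves each point strictly into its past, and commutes with the lattice translations.

By Lemma \ref{lem-m}, $\pi$ is a probability measure on $\TT^N\times(0,1)$ with
\begin{equation}\label{pi}
\pi(\sP\phi)=\pi(\phi),\qquad\pi(|\phi|)\le C\sup_x\int_0^1|\phi|\,d\theta .
\end{equation}
If $\phi\ge0$ is locally bounded in $\Omega$ and $\int_0^1\phi\,d\theta\le C\omega^2$, then $\sP\phi$ has the same two properties, by monotone convergence and interior estimates. This justifies the use of $\sP$ and $\pi$ below on functions bounded by $C\omega^2\Upsilon^2$.

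\begin{lemma}\label{lem-P}
We have $c\le\pi(g)=m(G1)\le C$. A continuous periodic function $D$ with $|D|\le C\Upsilon$ and $\sP D=D$ is constant.
\end{lemma}

\begin{proof}
The sets $\Omega(t)$ are connected. By the Harnack inequality, the kernel of $G$ is therefore bounded below by a positive constant on compact sets of pairs $(t,x),(t',x')\in\Omega$ with $t'<t$. The maximum principle gives $u_t\,\sP\phi\ge G(u_t\phi)$ for compactly supported $\phi\ge0$. So the kernel of $\sP$ has the same property.

By \eqref{pi}, $\pi$ gives mass at least $1/2$ to a fixed compact set. Invariance and periodicity then give $\pi\ge c_\eta\,dx\,d\theta$ on $\TT^N\times[\eta,1-\eta]$ for every $\eta>0$. By \eqref{green}, $\int_\eta^{1/2}g\,d\theta\ge c-C\eta$. This proves the lower bound for $\pi(g)$, and the upper bound is clear.

If $\sP D=D$, then $\sP|D-s|\ge|D-s|$ for every $s\in\R$, with equality $\pi$-a.e.\ by \eqref{pi}. At a point of equality, $D-s$ does not change sign in the past of that point. By periodicity it does not change sign at all. Hence $D$ is constant.
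\end{proof}

\subsection{Limits of touching sequences}

\begin{lemma}\label{lem-blow}
Suppose that one of the two limits of a touching sequence is $u_p$. Then along a subsequence $\kappa_n\to\kappa\in\R$, and there is $t_*$ such that, in $\Omega_*:=\Omega\cap\{t<t_*\}$, we have $D_n\to D$ locally uniformly and $v_n\to u_tD$ in $C^{1,2}_{loc}$. Moreover,
\begin{equation}\label{super}
D\ge-C\omega\Upsilon,\qquad D\ge\sP D+\kappa g\quad\text{in }\Omega_* .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} By Lemma \ref{lem-touch}, both limits equal $u=u_p$ on $(-\infty,t_0]\times\Omega(t_0)$. Where $u_n$ and $\tilde u_n$ are positive, $\partial_tv_n-\Delta v_n=a_nv_n$, with $a_n$ the mean of $f_u$ between $u_n$ and $\tilde u_n$. The $v_n$ are locally bounded below by Lemma \ref{lem-tail}(b), and $v_n(t_n,y_n)\le C$. By the Harnack inequality they are locally bounded in $\Omega\cap\{t<t_0\}$. So along a subsequence $v_n\to v$ in $C^{1,2}_{loc}$ there, and $D_n\to D:=v/u_t$. Lemma \ref{lem-tail}(b) gives $v\ge-C\omega$ for $\theta\ge\theta_0$. The first inequality in \eqref{super} now follows from \eqref{tailbar}.

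\textbf{Step 2.} We bound $\kappa_n$, and we bound $Z_n:=(\tilde w_n-w_n)/\delta_n$ up to the free boundary.

Let $t_1=t_0-1$. Choose $t_*<t_1$ so that $\overline{B_4(x)}\subset\Omega(t_1)$ for all $x\in\overline{\Omega(t_*)}$, and fix such an $x$. In this step we replace $\tilde u_n$ by $\tilde u_n(\cdot+C\delta_n,\cdot)$, so that $v_n\ge0$ on $(-\infty,t_1]\times B_4(x)$. This changes $Z_n$ by at most $Cu+o(1)$.

By \eqref{eq-w} and Step 1, the function $z_n=Z_n(t_1,\cdot)\ge0$ satisfies
\[
|\Delta z_n+\kappa_n|\le Lz_n+C\quad\text{in } B_4(x).
\]
The elliptic maximum principle gives $\kappa_n\le C(1+z_n(x))$. Since $\kappa_n\ge-C$, the elliptic Harnack inequality then gives $z_n\le C(1+z_n(x))$ in $B_1(x)$.

Now $Z_n$ is nondecreasing in $t$, vanishes outside $\tilde\Omega_n$, and satisfies $\partial_tZ_n-\Delta Z_n\le LZ_n+|\kappa_n|$ in $\tilde\Omega_n$. By Lemma \ref{lem-front}(a),
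\[
Z_n(t,x)\le C_5\big(1+z_n(x)\big)\tilde u_n(t,x)\quad\text{for } t\le t_1 .
\]
Choose $t<t_1$ with $0<u(t,x)<1/(4C_5)$. For large $n$,
\[
z_n(x)=Z_n(t,x)+\int_t^{t_1}v_n(s,x)\,ds\le\tfrac12\big(1+z_n(x)\big)+C .
\]
Thus $z_n(x)$ and $\kappa_n$ are bounded. For the original sequence we conclude that $|Z_n|\le Cu+o(1)$, locally uniformly for $x\in\overline{\Omega(t_*)}$ and $t\le t_*$.

\textbf{Step 3.} It follows that $Z_n$ converges locally uniformly to a continuous function $Z$, which vanishes outside $\Omega$ and equals $\int_0^\theta D\,d\vartheta$ in $\Omega_*$. The $a_n$ converge locally uniformly to $a$ and have bounded variation in $t$. So we may pass to the limit in $(\tilde F_n-F_n)/\delta_n=a_nZ_n-\int Z_n\,da_n$, and we get
\[
Z_t-\Delta Z+\lambda Z=\int_0^\theta(a+\lambda)D\,d\vartheta+\kappa\quad\text{in }\Omega_* .
\]
For $j\in\mathbb N$ put $Y=Z-\cA(\int_0^\theta\min\{D,j\}\,d\vartheta)-\kappa G1$. Then $Y=0$ on $\partial\Omega$, and $Y_t-\Delta Y+\lambda Y$ is nonnegative and nondecreasing in $t$. Both $Y$ and $Y(t+h,x)-Y(t,x)$, $h>0$, are bounded below by a multiple of $-\omega$. The maximum principle gives first $Y\ge0$ and then $Y(t+h,x)\ge Y(t,x)$. This means $D\ge\sP\min\{D,j\}+\kappa g$, and we let $j\to\infty$.
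\end{proof}

\subsection{Regularity of the speed}

\begin{lemma}\label{lem-lip}
For $p,p'\in\mathcal O$ we have $|\Lambda(p')-\Lambda(p)|+|\chi_{p'}-\chi_p|\le C|p'-p|$ on $\TT^N\times[0,\theta_0]$. If $x$ ranges over a bounded set and $\delta=|p'-p|+|s|$ is small, then
\begin{equation}\label{lipu}
|u_{p'}(t+s,x)-u_p(t,x)|\le u_p(t+C\delta,x)-u_p(t-C\delta,x)+C\delta e^{-\beta|t|}.
\end{equation}
In particular, the left side is $O(\delta)$ in $L^2(\R\times\Box)$.
\end{lemma}

\begin{proof}
Suppose that the first estimate fails for pairs $p_n,\tilde p_n$, with constants tending to infinity. Then $\delta_n:=|p_n-\tilde p_n|\to0$. Label the pairs so that $\kappa_n\ge0$, and shift the second wave so that $\min_{\Box\times[0,\theta_0]}D_n=0$. Since $|D_n(x+k,\theta)-D_n(x,\theta)|\le|k|$, a subsequence is a touching sequence. By Lemma \ref{lem-blow}, we may assume that $\kappa_n$ is bounded and that $D_n$ is bounded on $\Box\times[\eta,\theta_1]$.

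Therefore $M_n:=\max_{\Box\times[0,\theta_1]}D_n\to\infty$. Choose $C$ so that $\kappa_n\le C$, and so that $D_n\le M_n+C$ for $\theta\le\theta_1$ and $x$ within distance $3$ of $\Box$. For large $n$, Corollary \ref{cor-shift} applies to the pair $\tilde T_n+\delta_n(M_n+C)$, $T_n$, with $\eps=2C\delta_n$. At the maximum point of $D_n$ it gives $C\ge2C$, a contradiction.

For bounded $t$, \eqref{lipu} follows from Lemma \ref{lem-tail}(b). For large $t$, repeat the proof of that lemma with the barrier $\delta\omega e^{-\beta(t-p\cdot x)}$, using \eqref{decay} on $|x|=\delta^{-1/2}$, and then exchange $p$ and $p'$. The last assertion holds because $\|u_t\|_2\le C$.
\end{proof}

\begin{proposition}\label{prop-C11}
$\Lambda\in C^{1,1}_{loc}(\mathcal O)$.
\end{proposition}

\begin{proof}
Let $p'=p+q$ with $\delta=|q|$ small, and let $\ell'=\Lambda(p')$. Take a smooth partition of unity $\zeta_k=\zeta(\cdot-k)\ge0$, $k\in\Z^N$, with compact supports. Put
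\[
w_k(t,x)=w_{p'}(t+q\cdot k-h,x),\qquad h=C\delta .
\]
By Lemma \ref{lem-lip} we can choose $C$ so that, on the support of $\zeta_k$, the arrival time of $w_k$ lies between $T_p$ and $T_p+2h$. Then $Z:=\sum_k\zeta_k(w_k-w)$ is periodic, belongs to $\mathcal X$ and vanishes on $\partial\Omega$. By \eqref{eq-w},
\begin{equation}\label{Zeq}
Z-\cA Z=G\big[\ell-\ell'+E_1+E_2+J\big],
\end{equation}
where
\begin{gather*}
0\le E_1\le\ell'\,\one_{\{t\le T_p+2h\}},\qquad|E_2|\le\mathcal E(x):=C\sum_k\zeta_k\int_\R|\partial_tw_k-u|^2dt,\\
J=-2\dv\sum_kw_k\nabla\zeta_k+\sum_kw_k\Delta\zeta_k .
\end{gather*}

By Lemma \ref{lem-lip}, $\|\mathcal E\|_{L^1(\TT^N)}\le C\delta^2$, and $|GE_2|\le\mathcal B*\mathcal E$.

To estimate $GE_1$, let $y=w(t-2h,x)-w(t,x)+2hu(t,x)\ge0$. In $\Omega$,
\[
y_t-\Delta y=\ell\,\one_{\{t\le T_p+2h\}}+\int_{t-2h}^t\big[f(x,u(t,x))-f(x,u(s,x))\big]ds\ge\ell\,\one_{\{t\le T_p+2h\}}-Ly .
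\]
Hence $0\le GE_1\le Cy$, and $\|y\|_2\le Ch^2\|u_t\|_2\le C\delta^2$.

Finally, for bounded $k$, Lemma \ref{lem-lip} gives $w_k-w_0=(q\cdot k)u+O(\delta^2)$ in $L^2(\R\times\Box)$. Put $\psi_q=\sum_k(q\cdot k)\zeta_k$, whose gradient is periodic. Then
\[
J=J_q+\dv E_3+E_4,\qquad J_q:=-2\nabla\psi_q\cdot\nabla u-u\Delta\psi_q,\qquad\|E_3\|_2+\|E_4\|_2\le C\delta^2 .
\]

By the Hahn--Banach theorem, $m$ extends, with the bound \eqref{weaknorm}, to all periodic functions having a majorant $Y_1+Y_2$ of finite norm. Applying it to \eqref{Zeq} and using \eqref{green}, we get
\[
\big|(\ell'-\ell)\,m(G1)-m(GJ_q)\big|\le C|q|^2 .
\]
Here $m(G1)\ge c$, and $m(GJ_q)$ is linear in $q$. So $\Lambda$ has a first order expansion with a uniformly quadratic remainder at every point, which proves the proposition.
\end{proof}

\begin{proposition}\label{prop-xi}
For each $p\in\mathcal O$ there is $\xi:\Omega\to\R^N$ such that $\xi-x$ is periodic, $|\xi-x|\le C\Upsilon$, and
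\begin{equation}\label{xi}
\xi=\sP\xi+g\,\nabla\Lambda(p).
\end{equation}
If $p_n\to p$, $\delta_n\to0^+$ and $(p_n'-p_n)/\delta_n\to\nu$, then in $\Omega$
\[
\frac{T_{p_n'}-T_{p_n}}{\delta_n}\to\nu\cdot\xi\ \text{ locally uniformly},\qquad\frac{u_{p_n'}-u_{p_n}}{\delta_n}\to-(\nu\cdot\xi)u_t\ \text{ in } C^{1,2}_{loc}.
\]
Moreover, $p\cdot\nabla\Lambda(p)>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-lip}, the waves $u_{p_n'}$ and $u_{p_n}$ form a touching sequence in either order. By Lemma \ref{lem-blow} and \eqref{puls}, a subsequence of the first quotient converges in all of $\Omega$. Its limit $D$ has the following properties: $D-\nu\cdot x$ is periodic and $O(\Upsilon)$, $D(0,1/2)=0$, and $D=\sP D+g\,\nu\cdot\nabla\Lambda(p)$. By Lemma \ref{lem-P} these properties determine $D$. So the whole sequence converges, and $D$ is linear in $\nu$.

By \eqref{decay}, the periodic function $p\cdot\xi-t$ is $O(\Upsilon)$. Hence \eqref{pi} and \eqref{xi} give
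\[
\pi(g)\,p\cdot\nabla\Lambda(p)=\pi(t-\sP t).
\]
The right side is positive, because $\sP$ moves points strictly into the past.
\end{proof}

By the implicit function theorem, $c_*\in C^{1,1}(\Sph)$. This completes the proof of Theorem \ref{thm1}. We also see that $K=\{\Lambda\le\ell_0\}$ near $\partial K$.

With $X,X'$ denoting points of $\Omega$, we now define
\begin{equation}\label{def-A}
A(p):=\frac1{2\pi(g)}\int\pi(dX)\int\sP(X,dX')\,\big(\xi(X')-\xi(X)\big)\otimes\big(\xi(X')-\xi(X)\big).
\end{equation}
The inner integral is periodic in $X$, and $A(p)\le C\,\mathrm{Id}$ by \eqref{pi}. Let $|\nu|=1$, and let $X$ lie in a fixed compact set of $\pi$-measure at least $1/2$. Choose a translate of $\Box\times[1/4,1/2]$ in the past of $X$ on which $|\nu\cdot(\xi-\xi(X))|\ge1$. The lower bound for the kernel in the proof of Lemma \ref{lem-P} then gives $\nu\cdot A(p)\nu\ge c$. Thus
\begin{equation}\label{Abound}
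c\,\mathrm{Id}\le A(p)\le C\,\mathrm{Id}.
\end{equation}

\subsection{Convexity}\label{ss-convex}

\begin{proposition}\label{prop-convex}
Assume $(\mathbf{f_c})$. Let $p\in\mathcal O$ and $|\nu|=1$, and let $\nu'$ be the component of $\nu$ orthogonal to $p$. Then
\[
\liminf_{\delta\to0}\frac{\Lambda(p+\delta\nu)+\Lambda(p-\delta\nu)-2\Lambda(p)}{\delta^2}\ge c|\nu'|^2 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We average the arrival times. Let $\delta>0$ and $u^\pm=u_{p\pm\delta\nu}$, and put
\[
\bar\ell=\tfrac12(\ell^++\ell^-),\qquad\bar T(x,\theta)=\tfrac12\big(T^+(x,\theta)+T^-(x,\theta)\big).
\]
Let $\bar u(\cdot,x)$ be the inverse function of $\bar T(x,\cdot)$, extended by zero. It satisfies \eqref{puls} with slowness $p$. Define $\bar w$ and $\bar F$ from $\bar u$ as before.

At $t=\bar T(x,\theta)$ we have $\bar w=\theta t-\int_0^\theta\bar T\,d\vartheta$ and $\bar F=\int_0^\theta f\,d\bar T$, and the same formulas hold for $u^\pm$. Put $s=\frac12(T^+-T^-)(x,\theta)$, and evaluate all quantities with superscript $\pm$ at time $t\pm s$. Then
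\[
u^+=u^-=\bar u,\qquad\bar w=\tfrac12(w^++w^-),\qquad\bar F=\tfrac12(F^++F^-).
\]
Since $w^\pm$ are convex in time, it follows that for all $(t,x)$,
\begin{equation}\label{infconv}
\bar w(t,x)=\min_{r\in\R}\tfrac12\big[w^+(t+r,x)+w^-(t-r,x)\big].
\end{equation}

Differentiating $u^+=u^-$ gives $\nabla s=-(\nabla u^+-\nabla u^-)/(u_t^++u_t^-)$. Also $\nabla\bar w=\frac12(\nabla w^++\nabla w^-)$. Hence, in $\{\bar u>0\}$,
\[
\bar w_t-\Delta\bar w=\bar F-\bar\ell+E,\qquad E:=\frac{|\nabla u^+-\nabla u^-|^2}{2(u_t^++u_t^-)}\ge0 .
\]
At a point where $\bar u=0$, \eqref{infconv} shows that $\bar w$ is touched from above by a function $z$ with $z_t-\Delta z\ge-\bar\ell$ everywhere.

Let $0\le\psi\le1$ be a continuous, compactly supported function of $t-p\cdot x$, equal to $1$ on some interval, and supported inside $\Omega$. Put $E_0=\psi E$. For small $\delta$ we have shown that
\[
\bar w_t-\Delta\bar w\ge\bar F-\bar\ell+E_0\quad\text{in }\R\times\R^N
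\]
in the viscosity sense, and hence in distributions.

\textbf{Step 2.} The function $Y=\bar w-w$ belongs to $\mathcal X$ and is nonnegative on $\partial\Omega$. With $\mathcal E(x)=\int_\R|\bar u-u|^2dt$, Taylor's formula and an integration by parts give
\[
\bar F-F\ge aY-\int_0^\theta f_{uu}Y\,d\vartheta-C\mathcal E .
\]
By the maximum principle, $Y\ge\cA Y+G[E_0-(\bar\ell-\ell)-C\mathcal E]$. Since $m$ is a positive measure, \eqref{weaknorm} yields
\begin{equation}\label{conv1}
(\bar\ell-\ell)\,m(G1)\ge m(GE_0)-C\|\bar u-u\|_2^2 .
\end{equation}

\textbf{Step 3.} The function $\bar u$ lies between $u^+$ and $u^-$. By \eqref{lipu}, $|\bar u-u|/\delta$ is dominated by functions that converge in $L^2(\R\times\Box)$ as $\delta\to0$. It tends to zero a.e.\ by Proposition \ref{prop-xi}. So $\|\bar u-u\|_2^2=o(\delta^2)$.

Proposition \ref{prop-xi} also gives $s=\delta\,\nu\cdot\xi+o(\delta)$ and $\nabla u^+-\nabla u^-=-2\delta u_t\nabla(\nu\cdot\xi)+o(\delta)$ on the support of $\psi$. Hence
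\[
E_0/\delta^2\to E_*:=\psi\,u_t\,|\nabla(\nu\cdot\xi)|^2\quad\text{uniformly}.
\]
For fixed $t-p\cdot x$, the function $\xi-x$ is periodic in $x$. As $\nu'\perp p$, the mean of $\nu'\cdot\nabla(\nu\cdot\xi)$ over $\TT^N$ is therefore $|\nu'|^2$. Thus $\int_{\R\times\Box}E_*\ge c|\nu'|^2$.

Fix a small $\eta$. By periodicity and the lower bound for the kernel of $G$, we have $GE_*\ge c|\nu'|^2$ for $\eta\le\theta\le1-\eta$. We also have $a+\lambda\ge1$, $f_{uu}\le0$ and $-\int_\eta^{1-\eta}f_{uu}\,d\theta\ge c$. So the bracket defining $\cA GE_*$ is nonnegative, and is at least $c|\nu'|^2$ for $\theta\ge\eta$. Hence $\cA GE_*\ge c|\nu'|^2$ on $\{\theta\ge2\eta\}$. This set has $m$-measure at least $1-2\eta\|m\|\ge1/2$, because $m(u)=1$. Therefore $m(GE_*)=m(\cA GE_*)\ge c|\nu'|^2$, and \eqref{conv1} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}(i)]
By Propositions \ref{prop-C11} and \ref{prop-convex}, $\Lambda$ is locally convex. A short chord of $\partial K$ is almost orthogonal to $\nabla\Lambda$. Since $p\cdot\nabla\Lambda\ge c$ on $\partial K$, its direction satisfies $|\nu'|\ge c$, and $\Lambda$ is uniformly convex along it. Hence
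\[
\nabla\Lambda(p)\cdot(p'-p)\le-c|p'-p|^2\quad\text{for nearby } p,p'\in\partial K .
\]
A closed, connected and locally convex set is convex. So $K$ is a uniformly convex body with $C^{1,1}$ boundary. Passing to the polar body exchanges these two properties, so $W$ has them too. In particular, $\rho\in C^{1,1}_{loc}(\R^N\setminus\{0\})$.
\end{proof}

\section{Precise propagation profile of \eqref{fbp}}

Let $u^*$ be the solution with $\ell=\ell_0$ and initial function $\underline u$. By Lemma \ref{lem-width} it is a monotone front outside a ball. Since $\underline u\le u_p(C,\cdot)$ for all $p\in\partial K$, we have
\begin{equation}\label{rough}
\rho(x)-C\le T^*(x,\theta)\le C(1+|x|)\quad\text{for }\theta\le\theta_0 .
\end{equation}

\begin{lemma}\label{lem-reduce}
Every spreading solution satisfies $T^*(x)-C\le T(x,\theta)\le T^*(x)+C(\theta)$ for $0\le\theta<1$.
\end{lemma}

\begin{proof}
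For large $t$ we have $u(t,\cdot)\ge\underline u$, which gives the upper bound. By $(\mathbf{f_m})$, $\limsup_{t\to\infty}\sup_xu\le1$. Fix a small $\eps>0$ and a time $t_2$ with $u(t_2,\cdot)\le1+\eps/2$. This function has compact support. For large $t_1$, Lemma \ref{lem-FM} applies to $u^*$, and $u(t_2,\cdot)\le(u^*)^\eps(0,\cdot)$. Comparison gives the lower bound.
\end{proof}

So it suffices to prove the logarithmic estimates for $T^*$.

\subsection{The effective equation}
Multiply $\chi_p$ by a smooth function of $p$ that has compact support in $\mathcal O$ and equals $1$ near $\partial K$. The product, still denoted by $\chi_p$, is bounded and Lipschitz in $p\in\R^N$ for $\theta\le\theta_0$. To a function $\phi(x)$ we associate
\[
\Phi(x,\theta):=\phi(x)+\chi_{\nabla\phi(x)}(x,\theta).
\]
The next lemma gives a precise meaning to \eqref{effective}.

\begin{lemma}\label{lem-eff}
Let $\delta_n\to0^+$, $R_n=\delta_n^{-1/2}$ and $|x_n|\ge4R_n$. Let $\phi_n\in C^{1,1}(B_{2R_n}(x_n))$ satisfy $|\nabla^2\phi_n|\le C\delta_n$ and $p_n:=\nabla\phi_n(x_n)\to p$. Suppose that $T^*-\Phi_n$ attains its minimum over $B_{2R_n}(x_n)\times[0,\theta_0]$ at $(x_n,\theta_n)$. Then:
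\begin{enumerate}[\rm(a)]
\item $p\notin\operatorname{int}K$.
\item If $p\in\partial K$, then $(\Lambda(p_n)-\ell_0)/\delta_n$ is bounded below.
\item Suppose that $p\in\partial K$, and that $\delta_n^{-1}\nabla^2\phi_n(x_n+\cdot)$ converges locally uniformly to a constant matrix $M$ with $M\nabla\Lambda(p)=0$. Then
\[
\liminf_{n\to\infty}\frac{\Lambda(p_n)-\ell_0}{\delta_n}\ge\tr\big(A(p)M\big).
\]
\end{enumerate}
If the minimum is replaced by a maximum, then $p\in K$, the quotient in {\rm(b)} is bounded above, and in {\rm(c)} its upper limit is at most $\tr(A(p)M)$.
\end{lemma}

\begin{proof}
We may pass to subsequences. After lattice translations and time shifts, $x_n\to x_*\in\Box$, and the translates $u_n$ of $u^*$ converge to an entire front. This front satisfies $T(x)\ge p\cdot x-C$. So (a) follows from Lemma \ref{lem-speed}.

For (b) and (c) we may assume $\kappa_n:=(\ell_0-\Lambda(p_n))/\delta_n\ge-C$. Let $\tilde u_n=u_{p_n}$, and shift $u_n$ in time so that $T_n=\tilde T_n$ at $(x_n,\theta_n)$. By minimality, for $\theta\le\theta_0$,
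\begin{equation}\label{minim}
T_n-\tilde T_n\ge\phi_n(x)-\phi_n(x_n)-p_n\cdot(x-x_n)+\chi_{\nabla\phi_n(x)}-\chi_{p_n}\ge-C\delta_n\omega .
\end{equation}
So $(u_n,\tilde u_n)$ is a touching sequence. Lemma \ref{lem-blow} gives (b), together with a limit $(D,\kappa)$ satisfying \eqref{super}. For (c) we must show that $\kappa+\tr(A(p)M)\le0$.

We write $\xi$ in place of $\xi-x_*$, and put $V=D-\frac12\xi\cdot M\xi$. By Proposition \ref{prop-xi}, the middle expression in \eqref{minim}, divided by $\delta_n$, converges to
\[
\tfrac12\,y\cdot My+My\cdot(\xi-y),\qquad y=x-x_* .
\]
Hence $V\ge-C$ for $\theta\le\theta_0$. For $k\in\Z^N$, apply \eqref{tailbar} to a fixed multiple of
\[
D-Mk\cdot\xi+\tfrac12k\cdot Mk=V+\tfrac12(\xi-k)\cdot M(\xi-k),
\]
and evaluate the result for $x\in k+\Box$. This gives $V\ge-C\Upsilon^2$ in all of $\Omega_*$.

By \eqref{xi}, $\sP(M\xi)=M\xi$. So \eqref{super} becomes $V\ge\sP V+\psi$, where
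\[
\psi(X):=\kappa g(X)+\frac12\int\sP(X,dX')\,\big(\xi(X')-\xi(X)\big)\cdot M\big(\xi(X')-\xi(X)\big).
\]
The function $\psi$ is periodic, and $\pi(\psi)=\pi(g)\,[\kappa+\tr(A(p)M)]$.

For $X\in\Omega$, let $\underline V(X)$ be the infimum of $V$ over the lattice translates of $X$ that lie in $\Omega_*$. This function is periodic and finite, and $\underline V\ge-C\Upsilon^2$. Since $\sP$ involves only the past, $\underline V\ge\sP\underline V+\psi$. The truncations $V_j=\min\{\underline V,j\}$ are $\pi$-integrable and satisfy
\[
V_j\ge\sP V_j+\psi\,\one_{\{\underline V<j\}} .
\]
Integrating against $\pi$ and letting $j\to\infty$, we obtain $\pi(\psi)\le0$, as required.

For a maximum, let $u_n$ be the semi-wave and $\tilde u_n$ the translate of $u^*$. The same proof applies, with $-M$ in place of $M$.
\end{proof}

\subsection{Upper bound}
We bound the range $\Omega(t)$ from above, which means bounding $T^*$ from below.

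\begin{lemma}\label{lem-upper}
Let $\rho^-$ be the support function of a solid ellipsoid contained in $K$. Suppose that the ellipsoid meets $\partial K$ only at $p_0$, and let $e$ be the outer normal there. If
\[
\gamma\,|\nabla\Lambda(p_0)|<\tr\big(A(p_0)\nabla^2\rho^-(e)\big),
\]
then $T^*(x)\ge\rho^-(x)+\gamma\log|x|-C$ for $|x|\ge1$. For fixed $\gamma$, the constant $C$ is uniform over compact families of such ellipsoids.
\end{lemma}

\begin{proof}
Let $\phi_n=(1-\eps_n)\rho^-+\gamma\log|x|$ with $\eps_n\to0^+$. By \eqref{rough}, $T^*-\Phi_n$ attains its minimum over $\{|x|\ge1\}\times[0,\theta_0]$ at some point $(x_n,\theta_n)$. If the assertion fails, we can choose $\eps_n$ so that these minima tend to $-\infty$. Then $|x_n|\to\infty$, and we may assume $x_n/|x_n|\to\hat x$.

Apply Lemma \ref{lem-eff} with $\delta_n=1/|x_n|$. The limit $p=\nabla\rho^-(\hat x)$ lies in the ellipsoid, so part (a) forces $p=p_0$ and $\hat x=e$. Since $(1-\eps_n)\nabla\rho^-(x_n)\in K$ and $\nabla\Lambda(p_0)=|\nabla\Lambda(p_0)|\,e$, we have
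\[
\Lambda(p_n)\le\ell_0+\gamma\,|\nabla\Lambda(p_0)|\,\delta_n+o(\delta_n).
\]
The matrix $M=\nabla^2\rho^-(e)$ satisfies $Me=0$ by homogeneity. So this inequality contradicts part (c). For the uniformity, the same proof applies to a convergent sequence of ellipsoids.
\end{proof}

\subsection{Lower bound}

\begin{lemma}\label{lem-lower}
Let $\rho^+\in C^2(\R^N\setminus\{0\})$ be positively homogeneous of degree one. Suppose that $\rho^+\ge\rho$ on $\Sph$, with equality exactly at $e$, and put $p_0=\nabla\rho^+(e)$. If
\[
\gamma\,|\nabla\Lambda(p_0)|>\tr\big(A(p_0)\nabla^2\rho^+(e)\big),
\]
then $T^*(x)\le\rho^+(x)+\gamma\log|x|+C$ for $|x|\ge1$. For fixed $\gamma$, the constant $C$ is uniform over families of such functions that are compact in $C^2(\Sph)$.
\end{lemma}

\begin{proof}
Note that $p_0$ is the point of $\partial K$ that maximizes $p\cdot e$. Let $\phi_n=\rho^++\eps_n(\rho^+)^2+\gamma\log|x|$. By \eqref{rough}, $T^*-\Phi_n$ attains its maximum over $\{|x|\ge1\}\times[0,\theta_0]$ at some point $(x_n,\theta_n)$. If the assertion fails, we can choose $\eps_n\to0^+$ so that these maxima tend to $+\infty$. Then $|x_n|\to\infty$, and $\eps_n|x_n|$ is bounded by \eqref{rough}. We may assume that $x_n/|x_n|\to\hat x$ and $s_n:=2\eps_n\rho^+(x_n)\to s\ge0$.

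Lemma \ref{lem-eff}, with $\delta_n=1/|x_n|$, gives $(1+s)\nabla\rho^+(\hat x)\in K$. Taking the scalar product with $\hat x$, we get $(1+s)\rho^+(\hat x)\le\rho(\hat x)$. Hence $s=0$ and $\hat x=e$. The same computation shows that $(1+s_n)\nabla\rho^+(x_n)\notin K$. Therefore
\[
\Lambda(p_n)\ge\ell_0+\gamma\,|\nabla\Lambda(p_0)|\,\delta_n+o(\delta_n).
\]
This contradicts the maximum version of Lemma \ref{lem-eff}(c), with $M=\nabla^2\rho^+(e)$. Uniformity follows as before.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{ss-thm2}
Since $\partial K$ is $C^{1,1}$, there is $r_0>0$ such that each $p_0\in\partial K$ is the only point of $\partial K$ on some closed ball of radius $r_0$ contained in $K$. By \eqref{Abound} and $N\ge2$, Lemma \ref{lem-upper} applies to all these balls with one $\gamma=\gamma_0>0$. Given $x$, choose $p_0$ with $p_0\cdot x=\rho(x)$. Then $\rho^-(x)=\rho(x)$, and \eqref{low-log} follows from Lemma \ref{lem-reduce}.

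We next check that almost every direction is regular. The convex function $\rho$ is differentiable at almost every $e$, and at such $e$ the maximizer is unique. The Gauss map of $\partial K$ is Lipschitz. By Rademacher's theorem and the area formula, the points where it has no differential, or a singular one, are mapped to a null set.

Now let $e$ be regular, with maximizer $p_0$. The second fundamental form $S$ of $\partial K$ at $p_0$ is positive definite on $e^\perp$. Near $p_0$, the surface $\partial K$ consists of the points
\[
p_0+q-\big(\tfrac12q\cdot Sq+o(|q|^2)\big)e,\qquad q\perp e .
\]
The maximizers for nearby directions tend to $p_0$. Maximizing in $q$, we find that $\rho$ has a second order expansion at $e$, with $\nabla\rho(e)=p_0$, $\nabla^2\rho(e)e=0$, and $\nabla^2\rho(e)=S^{-1}$ on $e^\perp$.

Let $\eps>0$. Lemma \ref{lem-upper} applies to a small ellipsoid with a vertex at $p_0$ and second fundamental form $S+\eps\,\mathrm{Id}$ there. Its support function satisfies $\nabla^2\rho^-(e)=(S+\eps\,\mathrm{Id})^{-1}$ on $e^\perp$. Lemma \ref{lem-lower} applies to
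\[
\rho^+(x)=p_0\cdot x+\frac{x\cdot\nabla^2\rho(e)x+\eps\,(|x|^2-(x\cdot e)^2)}{2|x|}+C_\eps|x|\,\Big|\frac x{|x|}-e\Big|^4
\]
when $C_\eps$ is large. Both functions equal $r\rho(e)$ at $x=re$. Letting $r\to\infty$ and then $\eps\to0$, we obtain \eqref{exact}. \qed

\subsection{Completion of the proof of Theorem \ref{thm3}}
We now assume $(\mathbf{f_c})$.

\textbf{Step 1.} We prove (ii). By (i), there is $R_0$ such that for each $p_0\in\partial K$ some ball of radius $R_0$ contains $K$, and its boundary meets $K$ only at $p_0$. Apply Lemma \ref{lem-lower} to the support functions of these balls, using \eqref{Abound}. With \eqref{low-log} this gives
\begin{equation}\label{twosided}
\gamma_0\log|x|-C\le T^*(x)-\rho(x)\le\gamma_1\log|x|+C\quad\text{for } |x|\ge1 .
\end{equation}
By Lemma \ref{lem-reduce}, (ii) follows.

For any $y$, we have $u^*(T^*(y)+C,\cdot)\ge\underline u(\cdot-k)$, where $k$ is a lattice point nearest to $y$. So \eqref{twosided} also gives
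\begin{equation}\label{subadd}
T^*(x)\le T^*(y)+\rho(x-y)+C\log(2+|x-y|)\quad\text{for all } x,y .
\end{equation}

\textbf{Step 2.} We show that if $R$ is large and $|x|\ge2R$, then there is $y$ with
\begin{equation}\label{DP}
R/2\le|x-y|\le R,\qquad T^*(y)+\rho(x-y)\le T^*(x)+CR^{2/3}.
\end{equation}
Let $r=R^{2/3}$ and $\phi(y)=-(1-r^{-1/2})\sqrt{\rho(x-y)^2+r^2}$. Then $|\nabla^2\phi|\le C/r$ and $\nabla\phi\in(1-r^{-1/2})K$. Let $(y,\theta)$ minimize $T^*-\Phi$ over $\overline{B_R(x)}\times[0,\theta_0]$.

Suppose that $|x-y|<R/2$ along a sequence with $R\to\infty$. Then Lemma \ref{lem-eff} applies with $\delta=1/r$. By part (a), $\nabla\phi(y)$ approaches $\partial K$. Since $p\cdot\nabla\Lambda>0$, it follows that $\Lambda(\nabla\phi(y))\le\ell_0-cr^{-1/2}$, which contradicts part (b). Thus $|x-y|\ge R/2$ for large $R$. Comparing the values of $T^*-\Phi$ at $y$ and at $x$ gives \eqref{DP}.

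\textbf{Step 3.} We show that for each fixed $z$ with $|z|\ge1$,
\begin{equation}\label{flat}
\limsup_{|x|\to\infty}\big|T^*(x+z)-T^*(x)-\nabla\rho(x)\cdot z\big|\le C|z|^{4/5}.
\end{equation}
Let $|x|$ be large and $1\le|h|\le|x|^{2/3}$. Take $y$ as in \eqref{DP}, with $R=C|h|^{6/5}$. Apply \eqref{subadd} to the points $x\pm h$ and $y$, and use $|\nabla^2\rho|\le C/R$ near $x-y$. This gives
\[
T^*(x+h)+T^*(x-h)-2T^*(x)\le C\big(R^{2/3}+|h|^2/R\big)\le C|h|^{4/5}.
\]
Put $d_j=2^{-j}[T^*(x+2^jz)-T^*(x)]$, and choose $J$ so that $2^J|z|$ is comparable to $|x|^{1/2}$. For $j<J$, use the last inequality with centre $x+2^jz$ and $h=2^jz$. It gives $d_{j+1}\le d_j+C2^{-j/5}|z|^{4/5}$, and so $d_0\ge d_J-C|z|^{4/5}$. By \eqref{twosided}, $d_J=\nabla\rho(x)\cdot z+o(1)$ as $|x|\to\infty$. This is the lower bound in \eqref{flat}. The upper bound follows on replacing $(x,z)$ by $(x+z,-z)$.

\textbf{Step 4.} We prove (iii). Let $u$ be a spreading solution, and let $|x_n|\to\infty$. Choose $k_n\in\Z^N$ with $x_n-k_n\in\Box$. Along a subsequence, $x_n-k_n\to x_*$, $\nabla\rho(x_n)\to p\in\partial K$, and
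\[
u(t+T(x_n),x+k_n)\to\hat u(t,x)\quad\text{locally uniformly}.
\]
By Lemma \ref{lem-reduce} and \eqref{flat}, $\hat u$ is an entire front with
\[
|\hat T(x+z)-\hat T(x)-p\cdot z|\le C(1+|z|^{4/5})\quad\text{for all } x,z .
\]
By Proposition \ref{prop-liouville}, $\hat u$ is a time shift of $u_p$.

The arrival times $T(\cdot+k_n)-T(x_n)$ converge locally uniformly to $\hat T$. Indeed, the upper limit is at most $\hat T$ by the convergence of the solutions. The lower limit is at least $\hat T$ by Lemma \ref{lem-caf}(a) and the continuity of $\hat T$. In particular $\hat T(x_*)=0$, so $\hat u(t,x)=u_p(t+T_p(x_*),x)$.

The functions $u_p$ and $T_p$ depend continuously on $p$, and the sequence $x_n$ was arbitrary. In view of \eqref{puls}, this proves the second limit in (iii). It also proves the first limit along sequences on which $t-T(x)$ is bounded. Finally, both functions in that limit vanish for $t\le T(x)$, and both tend to $1$ uniformly as $t-T(x)\to\infty$. The theorem is proved. \qed

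\end{document}
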